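\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}[theorem]{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}[1]{\mathbb F_{#1}}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\supp}{\operatorname{Supp}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\fpr}{\operatorname{fpr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Random bases for primitive groups]{Random bases for primitive groups
and for completely reducible linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The probability that a random $c$-tuple is not a base for a permutation
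group is at most the sum of the $c$-th powers of the fixed point ratios of
its non-identity elements. This bound underlies the proof of the
Cameron--Kantor conjecture and the theorem of Duyan, Halasi and Podoski on
coprime primitive linear groups. We prove a converse: for every primitive
permutation group and every completely reducible linear group, the bound
gives the right number of random points up to an absolute constant factor.
For an arbitrary coprime linear group, the probability of a base is the
reciprocal of the expected order of the stabilizer, up to a bounded shift
in $c$. This determines exactly when a question of Pyber has a positive
answer. We also prove a random version of Pyber's base size conjecture.
\end{abstract}

\section{Introduction}
Let $G$ be a permutation group on a finite set $\Omega$. A tuple of points is
a base for $G$ if only the identity fixes it, and $b(G)$ denotes the least
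length of a base. Short bases are essential for computing with permutation
groups \cite{Seress}, and the simplest way to look for one is to pick points
at random. Let
\[
Pb(c,G,\Omega):=P(\text{a uniformly random element of }\Omega^c
\text{ is a base for }G).
\]

P.~J.~Cameron and W.~M.~Kantor \cite{CK} conjectured that a bounded number of
random points almost always form a base for a non-standard almost simple
primitive group. This was proved by M.~W.~Liebeck and A.~Shalev \cite{LS99},
and T.~C.~Burness, M.~W.~Liebeck and A.~Shalev \cite{BLS} completed the proof
that six points suffice. J.~B.~Fawcett \cite{Fawcett} studied the same problem
for groups of diagonal type. For an arbitrary primitive group of degree $n$,
L.~Pyber conjectured that $b(G)=O(\log|G|/\log n)$. The proof was completed by
H.~Duyan, Z.~Halasi and A.~Mar\'oti \cite{DHM} (see also \cite{HLM}). It shows
that a short base exists, but not that a random tuple is one.

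A linear group $G\leq GL(V)$ is coprime if $(|G|,|V|)=1$. D.~Gluck and
K.~Magaard \cite{GM} proved that these groups have bounded base size, and
Z.~Halasi and K.~Podoski \cite{HP} obtained $b(G)\leq 2$. L.~Pyber asked
whether $Pb(c,G,V)\to1$ as $|V|\to\infty$ for some constant $c$. H.~Duyan,
Z.~Halasi and K.~Podoski \cite{DHP} showed that this is true with $c=11$ for
primitive linear groups, and false in general.

The results on random bases quoted above all rest on one inequality. Let
$\fpr(g)$ be the proportion of points fixed by $g$, and put
\[
M(c,G,\Omega):=\sum_{g\in G}\fpr(g)^c .
\]
For a positive integer $c$ this is the expected order of the stabilizer of a
random $c$-tuple. Hence, omitting $G$ and $\Omega$ from the notation,
\begin{equation}\label{eq:union}
1-Pb(c)\leq M(c)-1 .
\end{equation}
A large expected value could be caused by rare tuples with huge stabilizers, so
it is not clear how much is lost here. Our first theorem says that for
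primitive groups only a constant factor in $c$ is lost.

\begin{thm}\label{thm:perm}
There is an absolute constant $C$ with the following property. If
$G\leq\sym(\Omega)$ is a finite primitive group and $Pb(c,G,\Omega)\geq 1/2$,
then
\[
\sum_{1\neq g\in G}\fpr(g)^{Cc}\;\leq\;1-Pb(c,G,\Omega)\;\leq\;
\sum_{1\neq g\in G}\fpr(g)^{c}.
\]
\end{thm}

The main part of the proof concerns linear groups, where we obtain more. If
$G\leq GL(V)$ is completely reducible, then $G$ permutes the summands of a
decomposition $V=V_1\oplus\ldots\oplus V_k$ in which the stabilizer of each
$V_i$ induces a primitive (in particular, irreducible) linear group on it. We
call the $V_i$ \emph{primitive blocks}.

\begin{thm}\label{thm:linear}
There is an absolute constant $C$ with the following property. Let $V$ be a
finite vector space over $\FF q$, and let $1\neq G\leq GL(V)$ be completely
reducible, with $k$ primitive blocks and base size $b$.
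\begin{enumerate}
\item For every integer $c\geq1$,
\[ 2-M(c)\leq Pb(c)\leq \frac1{M(c+Cb)} .\]
\item $M(Cb+j)\leq 2^{kq^{-j}}$ for every $j\geq0$.
\item If $G$ is coprime, then for every integer $c\geq6$,
\[ \frac1{M(c-6)}\leq Pb(c)\leq\frac1{M(c+2C)} .\]
\end{enumerate}
\end{thm}

This gives a complete answer to Pyber's question, even without the coprime
hypothesis.

\begin{cor}\label{cor:pyber}
Let $1\neq G_n\leq GL(V_n)$ be a sequence of completely reducible groups on
finite vector spaces. There is a constant $c$ with $Pb(c,G_n,V_n)\to1$ if and
only if both of the following hold.
\begin{enumerate}
\item $\min_{1\neq g\in G_n}|V_n:\Fix(g)|\to\infty$.
\item There is a constant $a$ such that, for all $n$ and all $x\geq1$, at most
$x^a$ elements $g\in G_n$ satisfy $|V_n:\Fix(g)|\leq x$.
\end{enumerate}
\end{cor}

Our estimates also give a random version of Pyber's base size conjecture. By
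the O'Nan--Scott theorem, its three types include all primitive groups which
preserve no product structure.

\begin{thm}\label{thm:basic}
There is an absolute constant $C$ with the following property. Let $G$ be a
primitive group of degree $n$ which is almost simple, of simple diagonal type,
or affine with a primitive linear group as point stabilizer. Assume that $G$ is
not $A_m$ or $S_m$ acting on subsets of a fixed size. Then for all integers
$j\geq1$ and $c\geq Cj\log|G|/\log n$ we have $Pb(c)\geq1-2^{-j}$.
\end{thm}

\begin{rem}\leavevmode
\begin{enumerate}
\item Transitivity is not enough in Theorem \ref{thm:perm}. For $C_p\wr C_2$ on
$2p$ points we have $Pb(2)=1/2$, but $M(c)\geq(p-1)2^{-c}$. Complete
reducibility is needed in Theorem \ref{thm:linear}. For the group of all
transvections of $\FF q^n$ with a given axis we have $b=1$ and
$Pb(c)=1-q^{-c}$, but $M(c)-1=(q^{n-1}-1)q^{-c}$.
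\item By Theorem \ref{thm:linear}, $O(b)+\log_qk$ random vectors are a base
with probability at least $1/2$. For coprime groups it gives
$Pb(c)\geq2^{-kq^{O(1)-c}}$. The diagonal group of \cite{DHP} has
$Pb(c)=(1-q^{-c})^k$ for $q>2$, so it is the worst example up to a bounded
shift in $c$.
\item The exception in Theorem \ref{thm:basic} is necessary. On $k$-subsets the
number of random points needed has order $(m/k)\log m$, by Theorem
\ref{thm:almostsimple}.
\item A group of diagonal matrices with entries $\pm1$ is a binary linear code.
Then $M$ is its weight enumerator and $Pb$ is the probability of correcting
random erasures. A.~Samorodnitsky \cite{Sam} discovered that the behaviour of a
code under erasures controls its weight enumerator (see also \cite{HSS}). This
suggested part (1) of Theorem \ref{thm:linear}, although our proof is different.
\item We use the classification of finite simple groups, and we do not compute
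the constants $C$.
\end{enumerate}
\end{rem}

All groups are finite and act on the right. Logarithms are to base $2$. The
letters $C$ and $\eps$ denote positive absolute constants, which may change
from one occurrence to the next. For a linear map, $\supp(g)$ is the
codimension of its fixed space $\Fix(g)$.

\section{Bounds on $Pb(c,G,\Omega)$ in terms of fixed point ratios}
Our upper bounds for $Pb$ come from an independence argument for actions on
products.

\begin{defin}
Suppose that $\Omega=\prod_{i\in I}\Omega_i$, and that each $g\in G$ permutes
$I$ and acts through bijections $\Omega_i\to\Omega_{i^g}$. Let $S(g)$ be the
set of those $i$ for which $i^g\neq i$ or $g$ acts non-trivially on $\Omega_i$.
A subgroup $K$ is \emph{faithful on} $S\subseteq I$ if
$S(g)\cap S\neq\emptyset$ for all $1\neq g\in K$.
\end{defin}

\begin{lem}\label{lem:indep}
In this situation, let $t>0$ satisfy the following conditions.
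\begin{enumerate}
\item $\fpr(g)^t\leq2^{-|S(g)|}$ for all $g\in G$.
\item $M(t,K,\Omega)\leq2^{|S|}$ whenever $K\leq G$ is faithful on $S$.
\end{enumerate}
Then $Pb(c)\,M(c+2t)\leq1$ for every integer $c\geq1$.
\end{lem}
\begin{proof}
Let $K$ be the stabilizer of a random $c$-tuple. Call $g\in G$ \emph{good} if
$g\in K$ and $K$ is faithful on $S(g)$. The event $g\in K$ depends only on the
coordinates in $S(g)$. The event that $K$ is faithful on $S(g)$ depends only on
the remaining coordinates, and it holds if the tuple is a base. Hence
$P(g\text{ is good})\geq Pb(c)\fpr(g)^c$, and so
\[
Pb(c)\,M(c+2t)\leq E\Big(\sum_{g\text{ good}}\fpr(g)^{2t}\Big).
\]
If there are good elements, let $g_0$ be one with the largest fixed point
ratio. The inner sum is at most
\[
\fpr(g_0)^t\,M(t,K,\Omega)\leq2^{-|S(g_0)|}\,2^{|S(g_0)|}=1.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:coprime}
If $G\leq GL(V)$ is coprime, then $Pb(c)\geq1/M(c-6)$ for all $c\geq6$.
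\end{lem}
\begin{proof}
Let $K$ be the stabilizer of the first $c-2$ random vectors. By \cite{HP}, $K$
has a base of length two. Whether a pair is a base for $K$ depends only on its
image in $V/C_V(K)$. So the last two vectors complete a base with probability
at least $|V:C_V(K)|^{-2}$.

Let $\chi$ be the Brauer character of $K$ on $[V,K]\simeq V/C_V(K)$. Then
$\sum_{g\in K}\chi(g)=0$ and $\operatorname{Re}\chi(g)\geq\chi(1)-2\supp(g)$.
Thus some $g\in K$ has $\supp(g)\geq\chi(1)/2$, and
\[
|V:C_V(K)|^2\leq\sum_{g\in K}\fpr(g)^{-4}.
\]
The right-hand side has expectation $M(c-6)$. Now apply Jensen's inequality.
\end{proof}

\begin{lem}\label{lem:comm}
Let $N\leq\sym(\Omega)$ be transitive and normalised by $g\in\sym(\Omega)$.
Then $\fpr(g)^{2c}\leq M(c,N,\Omega)/|g^N|$ for all $c\geq1$.
\end{lem}
\begin{proof}
For a random $x\in N$, each point is fixed by $g^x$ with probability $\fpr(g)$.
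Hence $E(\fpr(g^{-1}g^x))\geq\fpr(g)^2$. The element $g^{-1}g^x$ is uniformly
distributed on a subset of $N$ of size $|g^N|$, so the claim follows from
Jensen's inequality.
\end{proof}

\section{Bounds for the number of elements of small support}
In this section $T$ is a non-Abelian simple group. We use that $T$ is
$2$-generated, so $|\Aut(T)|\leq|T|^2$, and that $\operatorname{Out}(T)$ is
solvable. Our main tool is the following result.

\begin{thm}[Liebeck and Shalev \cite{LS01}]\label{thm:LS}
There is an absolute constant $C_0\geq1$ such that $Y^m=T$ whenever $Y$ is a
normal subset of $T$ with $|Y|>1$ and $m\geq C_0\log|T|/\log|Y|$.
\end{thm}

\begin{defin}
A \emph{length} on a group is a non-negative class function $\lambda$ with
$\lambda(1)=0$, $\lambda(x^{-1})=\lambda(x)$ and
$\lambda(xy)\leq\lambda(x)+\lambda(y)$. For example,
\[ h(\alpha):=\log|T:C_T(\alpha)| \]
is a length on $\Aut(T)$, and $h(\alpha)\geq2$ for $\alpha\neq1$.

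An \emph{atom} of a group $X$ is a non-trivial perfect subnormal subgroup $L$
with a unique maximal normal subgroup $L^-$. The simple group $T_L=L/L^-$ is its
\emph{head}. For $g\in X$ put
\[
\theta(L,g):=
\begin{cases}
\log|T_L|&\text{if }L^g\neq L,\\
h(\alpha)&\text{if }L^g=L\text{ and $g$ induces $\alpha$ on }T_L.
\end{cases}
\]
\end{defin}

The next lemma goes back to Wielandt \cite{Wielandt}.

\begin{lem}\label{lem:wielandt}
Let $L$ be an atom and $B$ a subnormal subgroup of $X$. If $L\not\leq B$, then
$[L,B]\leq L^-$. Consequently, distinct atoms $L_1,\ldots,L_r$ generate a group
of order at least $\prod_j|T_{L_j}|$.
\end{lem}
\begin{proof}
We use induction on $|X|$, so we may assume $X=\langle L,B\rangle$. If $L=X$,
then $B\leq L^-$, so let $L\neq X$. The normal closure of $B$ is proper, so it
does not contain $L$. Thus we may assume that $B$ is normal.

The normal closure $N$ of $L$ is proper and equals $L(B\cap N)$. By induction,
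$[L,B\cap N]\leq L^-$. For $x\in B$ we have $N=L^x(B\cap N)$, so $L^x$ acts
non-trivially on $T_L$. By induction again, $L\leq L^x$. Hence $B$ normalises
$L$, and $[L,B]\leq L\cap B\leq L^-$.

For the last claim, list the atoms by non-decreasing order. Then
$\langle L_1,\ldots,L_{j-1}\rangle$ centralises $T_{L_j}$, so it meets $L_j$
inside $L_j^-$.
\end{proof}

\begin{lem}\label{lem:growth}
Let $\lambda$ be a length on $X$, let $L$ be an atom with head $T$, and let
$\delta>0$. Suppose that $\lambda(x)+\lambda(y)\geq\delta$ whenever $x,y\in L$
generate $L$ modulo $L^-$.
\begin{enumerate}
\item The elements of $N_X(L)$ of length at most $s$ induce at most
$|T|^{Cs/\delta}$ automorphisms of $T$.
\item $\theta(L,g)\leq C\delta^{-1}\lambda(g)\log|T|$ for all $g\in X$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Y_s$ be the image in $T$ of $\{x\in L\mid\lambda(x)\leq s\}$. If
$|Y_s|>1$, then $Y_s^m=T$ for some $m\leq2C_0\log|T|/\log|Y_s|$. Lifting two
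generators of $T$ gives $\delta\leq2ms$. So in all cases
$|Y_s|\leq|T|^{4C_0s/\delta}$.

Fix $x,y\in L$ whose images generate $T$. The automorphism induced by
$g\in N_X(L)$ is determined by the images of $[x,g]$ and $[y,g]$, which lie in
$Y_{2\lambda(g)}$. This proves (1). It also proves (2) when $L^g=L$, because the
set of automorphisms in (1) is invariant under conjugation by $T$.

If $L^g\neq L$, then $[L,L^g]\leq L^-$ by Lemma \ref{lem:wielandt}. For
$x,y\in L$, the element $[[x,g],y]$ lies in $L$, has length at most
$4\lambda(g)$, and is congruent to $[x^{-1},y]$ modulo $L^-$. So
$Y_{4\lambda(g)}$ contains all commutators of $T$. One of two generators of $T$
has at least $|T|^{1/2}$ conjugates, so there are at least $|T|^{1/2}$
commutators. Hence $\lambda(g)\geq\eps\delta$, as required.
\end{proof}

Taking $X=\Aut(T)$, $\lambda=h$ and $\delta=\log|T|$, we obtain the following.

\begin{cor}\label{cor:zeta}
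At most $2^{Cs}$ automorphisms of $T$ satisfy $h(\alpha)\leq s$. Hence
$\sum_{\alpha\neq1}2^{-Ch(\alpha)}\leq1/2$ for a suitable absolute constant $C$.
\end{cor}

\begin{defin}
A \emph{local group} is a group $X$ of one of the following types, equipped
with a number $d$ and a length $\lambda$.
\begin{enumerate}
\item[(a)] $X$ is a primitive permutation group of degree $d\geq2$, and
$\lambda(g)$ is the proportion of points moved by $g$.
\item[(b)] $X$ is a primitive linear group on a finite vector space $W$.
\item[(c)] $X$ is an almost simple group, acting by conjugation on its socle $W$.
\end{enumerate}
In types (b) and (c) we put $d=\log|W|$ and $\lambda(g)=d^{-1}\log|W:C_W(g)|$.
In all types, $1/d\leq\lambda(g)\leq1$ for $g\neq1$.
\end{defin}

\begin{thm}\label{thm:local}
Let $X$ be a local group.
\begin{enumerate}
\item $\theta(L,g)\leq C\lambda(g)\log|T_L|$ for every atom $L$ and every
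$g\in X$.
\item There is a normal subgroup $X^0$ such that $X/X^0$ is trivial or almost
simple and, for every $s\geq0$, at most $2^{Csd}$ elements of $X^0$ have length
at most $s$. In type (a) we may take $X^0=X$, unless $d\geq5$ and $X\geq A_d$.
\end{enumerate}
\end{thm}
\begin{proof}
In type (c) the socle is the only atom, and the theorem follows from Corollary
\ref{cor:zeta} with $X^0=X$. So let $X$ be of type (a) or (b). Let $F$ be its
Fitting subgroup and $E$ the product of its components.

First we show that $\lambda(x)\geq1/2$ for all $1\neq x\in F$. In type (a), $F$
is trivial or regular. In type (b) we use the standard structure theory (compare
\cite[Section 4]{DHP}). Let $n=\dim W$, and let $A$ be a maximal Abelian normal
subgroup. Normal subgroups act homogeneously, so $A$ spans a field $\mathbb K$
of endomorphisms. Thus $A$ is cyclic, its non-identity elements have length $1$,
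and $D=C_X(A)$ has index at most $n$. The group $F_0=F\cap D$ has centre $A$.
Its class is at most $2$, as otherwise the penultimate non-trivial term of its
lower central series would be a non-central Abelian normal subgroup,
contradicting the choice of $A$. So every $x\in F\setminus A$ has a non-trivial
commutator in $A$, whence $\lambda(x)\geq1/2$.

It follows that elements of length less than $1/4$ centralise $F$. Since
$C_X(FE)\leq F$, we also get
\begin{equation}\label{eq:CE}
\lambda(g)\geq1/4\quad\text{for all }1\neq g\in C_X(E).
\end{equation}

A component is normal in $E$, and $E$ is transitive in type (a) and homogeneous
in type (b). So a component fixes no point, respectively no non-zero vector,
and Lemma \ref{lem:growth} applies to it with $\delta=1$. Hence there is an
absolute constant $0<\eps_0\leq1/8$ such that all elements of length less than
$\eps_0$ centralise $F$ and normalise every component.

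Now let $L$ be any atom, and let $x,y\in L$ generate $L$ modulo $L^-$. Suppose
that $\lambda(x)+\lambda(y)<\eps_0$. Then $L_0=\langle x,y\rangle$ centralises
$F$ and normalises every component. Outer automorphism groups of simple groups
are solvable, so the last term of the derived series of $L_0$ lies in
$E\,C_X(FE)$, and therefore in $E$. This term covers $T_L$, so $L\leq E$. Then
$L$ is a component, and $\lambda(x)+\lambda(y)\geq1$, a contradiction. Thus
Lemma \ref{lem:growth} applies with $\delta=\eps_0$, which proves (1).

Next we prove (2) in type (a). If $d\geq5$ and $X\geq A_d$, take $X^0=1$.
Otherwise $X$ has a base of size $b\leq C\sqrt d$, by \cite{HLM}. We may assume
$sd\geq1$. A random translate of this base contains on average at most $sb$
points moved by a given element of length at most $s$. So there is a translate
on which at least half of these elements move at most $2sb$ points. Elements are
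determined by their action on a base, so their number is at most
$2(bd+1)^{2sb}\leq2^{Csd}$.

Finally we prove (2) in type (b). Representatives of the cosets of $A$ in $F_0$
afford distinct linear characters of $F_0$ under conjugation. They are therefore
linearly independent over $\mathbb K$, and $|F_0:A|\leq n^2$. The group $C_D(E)$
acts on $F_0$ with kernel $A$. It induces at most $n^{4\log n}$ automorphisms on
$F_0/A$. The automorphisms of $F_0$ which are trivial on $A$ and on $F_0/A$
correspond to homomorphisms $F_0/A\to A$, so there are at most $n^2$ of them.
Hence
\[ |C_X(E)|\leq n\cdot|A|\cdot n^{2+4\log n}\leq|W|^C. \]

Let $T_1,\ldots,T_r$ be the heads of the components. Let $\FF Q$ be the
endomorphism field of an irreducible $E$-submodule of $W$. Over $\FF Q$ this
submodule is a tensor product of modules for the components, of dimensions
$n_1\geq\ldots\geq n_r\geq2$, say. Thus $r\leq\log n$ and
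$|T_j|\leq Q^{n_j^2}$. As
$\sum_{j\geq2}n_j^2\leq n_1\sum_{j\geq2}n_j\leq\prod_jn_j$, we have
$\prod_{j\geq2}|T_j|\leq|W|$.

If $|T_1|>|W|$, then the first component is normal in $X$, and we let $X^0$ be
its centralizer. Otherwise let $X^0=X$. In both cases the product $\Pi$ of the
orders of the heads of the components in $X^0$ is at most $|W|^2$. So
$|X^0|\leq|C_X(E)|\,r!\,\Pi^2\leq|W|^C$, which proves the claim for
$s\geq\eps_0$. For $s<\eps_0$, the elements of $X^0$ of length at most $s$
normalise every component. By \eqref{eq:CE} they are determined by the
automorphisms which they induce on the heads. By Lemma \ref{lem:growth}, their
number is at most $\Pi^{Cs}\leq|W|^{2Cs}$.
\end{proof}

\section{Proof of Theorem \ref{thm:linear}}
We work in a setting which also covers some non-affine primitive groups. Let
$V=\prod_{i\in I}V_i$ be a direct product of non-trivial groups. Let
$G\leq\Aut(V)$ permute the $V_i$, and assume that the stabilizer of each $V_i$
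induces on it a local group of type (b) or (c). Put
\[
\ell(g):=\log|V:C_V(g)|,\qquad\text{so that }\fpr(g)=2^{-\ell(g)}.
\]
For $J\subseteq I$ let $V_J=\prod_{i\in J}V_i$. Fix $\beta\geq1$ such that
\begin{equation}\label{eq:beta}
|N|\leq|V_J|^\beta\quad\text{whenever $N\leq G$ and $S(g)\subseteq J$ for all }g\in N.
\end{equation}
If $G$ has a base of length $b\geq1$, then $\beta=b$ will do, since such an $N$
changes only the $V_J$-components of the base.

As in \cite{DHM}, we arrange the factors in a forest. On each orbit of $G$ on
$I$ choose a maximal chain of systems of imprimitivity. The \emph{nodes} are the
blocks of these systems, ordered by inclusion. The roots are the orbits, and the
leaves are the elements of $I$. The stabilizer $G_v$ of a node $v$ induces a
local group $X_v$, acting on the children of $v$ or, for a leaf, on $V_v$. We
write $d_v$ and $X_v^0$ for its data from Theorem \ref{thm:local}, and put
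$w_v=\log|V_v|$.

The \emph{label} of $g$ at $v$ is the bijection induced by $g$ from the children
of $v$ to those of $v^g$. For a leaf it is the isomorphism $V_v\to V_{v^g}$. If
$g$ fixes $v$, then the label is an element of $X_v$, and $\lambda_v(g)$ denotes
its length. If $g$ moves $v$, put $\lambda_v(g)=1$. Let $\nu(g)$ be the number
of nodes which are fixed by $g$ and have a non-trivial label.

A cycle of $g$ of length $u\geq2$ on the leaves contributes at least
$(u-1)w_i\geq uw_i/2$ to $\ell(g)$, where $i$ is any leaf in the cycle. Every
moved leaf lies in exactly one moved child of a fixed node. Therefore
\begin{equation}\label{eq:cost}
\sum_{v^g=v}\lambda_v(g)w_v=\sum_{i\in I}\lambda_i(g)w_i\leq2\ell(g).
\end{equation}
In particular, $|S(g)|\leq2\ell(g)$. Define
\[
\kappa_v(g):=\begin{cases}\lambda_v(g)w_v&\text{if }v^g=v,\\
d_v&\text{if }v^g\neq v.\end{cases}
\]
The moved nodes have altogether at most twice as many children as there are
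moved leaves. So \eqref{eq:cost} gives
\begin{equation}\label{eq:kappa}
\sum_v\kappa_v(g)\leq8\ell(g).
\end{equation}

The groups $X_v$ may be much larger than $|V_v|^\beta$, because one composition
factor of $G$ can act at many nodes. The next lemma controls this.

\begin{lem}\label{lem:atoms}
For every $g\in G$ we have $\sum_L\theta(L,g)\leq C\beta\ell(g)$, where $L$ runs
over the atoms of $G$.
\end{lem}
\begin{proof}
Call $v$ a \emph{first node} of $L$ if $L$ has trivial labels at all proper
ancestors of $v$ and induces a non-trivial subgroup $\bar L$ of $X_v$. Then
$\bar L$ is an atom of $X_v$ with the same head as $L$. Moreover, $L$ acts
trivially on every $V_i$ which does not lie below or at a first node.

Let $C_1\geq1$ be the constant in Theorem \ref{thm:local}(1). We claim that
\begin{equation}\label{eq:first}
\theta(L,g)\leq C_1\lambda_v(g)\log|T_L|\quad\text{for every first node $v$ of }L.
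\end{equation}
This is trivial if $g$ moves $v$. Suppose that $g$ fixes $v$ and has label
$\bar g$. If $L^g\neq L$, then $L^g$ centralises $T_L$ by Lemma
\ref{lem:wielandt}, so $\bar L^{\bar g}\neq\bar L$. Thus
$\theta(L,g)=\theta(\bar L,\bar g)$ in all cases, and \eqref{eq:first} follows.

For $0\leq t<1$, let $\mathcal A_t$ be the set of atoms with
$\theta(L,g)>C_1t\log|T_L|$. Let $J_t$ be the union of the nodes $v$ with
$\lambda_v(g)>t$. By \eqref{eq:first}, the group generated by $\mathcal A_t$ acts
trivially on $V_i$ for $i\notin J_t$. Lemma \ref{lem:wielandt} and
\eqref{eq:beta} give
\[
\sum_{L\in\mathcal A_t}\log|T_L|\leq\beta\sum_{i\in J_t}w_i .
\]
Integrating over $t$, we get
\[
\frac1{C_1}\sum_L\theta(L,g)\leq\beta\sum_{i\in I}w_i\max_{v\ni i}\lambda_v(g).
\]
If a node is moved, then so are its leaves. Hence the maximum is at most
$\lambda_i(g)+\sum_{v\ni i,\,v^g=v}\lambda_v(g)$. By \eqref{eq:cost}, the
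right-hand side is at most $4\beta\ell(g)$.
\end{proof}

\begin{thm}\label{thm:key}
There is an absolute constant $C$ such that, if $K\leq G$ is faithful on
$S\subseteq I$ and $0<z\leq1$, then
\[
\sum_{g\in K}2^{-C\beta\ell(g)}z^{\nu(g)}\leq2^{z|S|}.
\]
\end{thm}
\begin{proof}
List the nodes which meet $S$ as $v_1,\ldots,v_N$, each after its ancestors. An
element of $K$ is determined by its labels at these nodes. We shall sum over the
labels one node at a time.

Let $R_v$ be the group of elements of $G$ with trivial labels at all proper
ancestors of $v$. It is normal in $G_v$. It is also subnormal in $G$, since
$R_u$ is normal in $R_v$ for each child $u$ of $v$. Call $v$ \emph{heavy} if
$R_v$ has non-trivial image in $X_v/X_v^0$. In that case the image contains the
simple socle $T$ of $X_v/X_v^0$. A subnormal subgroup $L_v$ of $R_v$ which is
minimal subject to mapping onto $T$ is an atom of $G$ with head $T$. It is
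unique, by Lemma \ref{lem:wielandt} and because $T$ is non-Abelian. Therefore
$G_v$ normalises $L_v$, and
\begin{equation}\label{eq:head}
x\in G_v\text{ centralises the head of }L_v\iff
\text{the label of $x$ at $v$ lies in }X_v^0 .
\end{equation}

Call $v_j$ \emph{new} if it is heavy and its atom differs from those of all
earlier heavy nodes. Put $\theta_v(g)=\theta(L_v,g)$ if $v$ is new, and
$\theta_v(g)=0$ otherwise. By \eqref{eq:head}, this depends only on the label of
$g$ at $v$. Let $C_2$ be a large absolute constant, and set
\[
f_v(g):=2^{-C_2(\kappa_v(g)+\theta_v(g))}\cdot
\begin{cases}z&\text{if $g$ fixes $v$ with non-trivial label},\\
1&\text{otherwise}.\end{cases}
\]
By \eqref{eq:kappa} and Lemma \ref{lem:atoms}, for a suitable $C$ we have
\begin{equation}\label{eq:product}
2^{-C\beta\ell(g)}z^{\nu(g)}\leq\prod_{j=1}^Nf_{v_j}(g).
\end{equation}

Fix the labels at $v_1,\ldots,v_{j-1}$, and let $v=v_j$. If $g$ and $g'$ have
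these labels, then $g'g^{-1}\in R_v$. In particular, $v^g$ is determined. Put the
labels of $g$ and $g'$ at $v$ in the same \emph{class} if $g'g^{-1}$ induces an
element of $X_v^0$. We claim that
\begin{equation}\label{eq:classes}
\sum_{\text{classes}}2^{-C_2\theta_v}\leq2 .
\end{equation}
If $v$ is not heavy, there is only one class. The same is true if $v$ is heavy
but not new. Indeed, $g'g^{-1}$ then has trivial label at an earlier node with
the same atom, and we apply \eqref{eq:head} at both nodes. Now let $v$ be new.
Then $L_v^g$ is determined, and the classes correspond to distinct isomorphisms
from the head $T$ of $L_v$ to that of $L_v^g$. If $L_v^g\neq L_v$, there are at
most $|T|^2$ classes, each of weight $|T|^{-C_2}$. If $L_v^g=L_v$, we use
Corollary \ref{cor:zeta}. This proves \eqref{eq:classes}.

Suppose that $v^g\neq v$. Each class has at most $|X_v^0|\leq2^{Cd_v}$ labels,
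and $\kappa_v=d_v$. So the sum of $f_v$ over the possible labels is at most $1$,
provided that $C_2$ is large.

Suppose that $v^g=v$, and put $y_v=w_v/d_v\geq1$. The trivial label contributes
at most $1$. A non-trivial label has $u\leq\lambda_vd_v<u+1$ for some integer
$u\geq1$, and then $\kappa_v\geq uy_v$. Two such labels in the same class differ
by an element of $X_v^0$ of length at most $2(u+1)/d_v$. So by Theorem
\ref{thm:local}(2), a class contains at most $2^{2C(u+1)}$ of them. For large
$C_2$, the sum of $f_v$ over the possible labels is therefore at most
\[
1+2z\sum_{u\geq1}2^{2C(u+1)-C_2uy_v}\leq1+z\,2^{-y_v-2}.
\]

We have $y_v=1$ for a leaf. For any other node, $y_v$ is the common value of $w$
on its children. Going up from a leaf, the values $y_v$ are thus at least
$1,1,2,4,8,\ldots$, so $\sum2^{-y_v-2}<1/2$ along each path to a root. Summing
\eqref{eq:product} successively over the labels at $v_N,\ldots,v_1$, we obtain
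the bound
\[
\prod_{j=1}^N\big(1+z\,2^{-y_{v_j}-2}\big)\leq e^{z|S|/2}\leq2^{z|S|}.\qedhere
\]
\end{proof}

Taking $z=1$ verifies the second condition of Lemma \ref{lem:indep} with
$t=C\beta$. The first condition holds for $t\geq2$, because
$|S(g)|\leq2\ell(g)$. This gives the following.

\begin{cor}\label{cor:converse}
$Pb(c,G,V)\,M(c+C\beta,G,V)\leq1$ for every integer $c\geq1$.
\end{cor}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Let the $V_i$ be the primitive blocks, and take $\beta=b$. Part (1) follows from
\eqref{eq:union} and Corollary \ref{cor:converse}. Part (3) follows from part
(1), Lemma \ref{lem:coprime} and the bound $b\leq2$ of \cite{HP}.

Each node counted by $\nu(g)$ gives a $g$-invariant subspace on which $g$ is
non-trivial, namely the leaf itself or the sum of the moved children. These
subspaces are independent, so $\nu(g)\leq\supp(g)$. Theorem \ref{thm:key} with
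$K=G$, $S=I$ and $z=q^{-j}$ now gives
\begin{equation}\label{eq:explicit}
M(C\beta+j,G,V)\leq2^{kq^{-j}},
\end{equation}
which is part (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pyber}]
If $Pb(c,G_n,V_n)\to1$, then $b(G_n)\leq c$ for large $n$. So
$M(c',G_n,V_n)\to1$ for $c'=c+Cc$, by Theorem \ref{thm:linear}(1). This gives
(1). It also shows that, for large $n$, at most $2x^{c'}$ elements have
$|V_n:\Fix(g)|\leq x$. Only the identity is counted when $x<2$, so (2) follows.

Conversely, (2) implies that $M(a+1,G_n,V_n)$ is bounded, and then (1) gives
$M(a+2,G_n,V_n)\to1$. Now use \eqref{eq:union}.
\end{proof}

\section{Proofs of Theorems \ref{thm:perm} and \ref{thm:basic}}
We begin with almost simple groups. For those of Lie type we use the following
two results.

\begin{thm}\label{thm:characters}
Let $T$ be a simple group of Lie type.
\begin{enumerate}
\item \textup{(Larsen and Tiep \cite{LT})} For all $g\in T$ and
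$\chi\in\operatorname{Irr}(T)$,
\[ |\chi(g)|\leq\chi(1)^{1-\eps\log|g^T|/\log|T|}. \]
\item \textup{(Liebeck and Shalev \cite{LS05})}
$\sum_{\chi\in\operatorname{Irr}(T)}\chi(1)^{-2}\leq C$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:almostsimple}
Let $H\leq\sym(\Delta)$ be an almost simple primitive group of degree $n$ with
socle $T$. Put $\tau=(m/k)\log m$ if $T=A_m$ and $\Delta$ is the set of
$k$-subsets, where $k<m/2$. Otherwise put $\tau=\log|T|/\log n$. Then
$M(C\tau,H,\Delta)\leq3/2$, and $Pb(c,T,\Delta)\geq1/2$ implies $\tau\leq Cc$.
\end{thm}
\begin{proof}
We may ignore finitely many groups. By Lemma \ref{lem:comm} and Corollary
\ref{cor:zeta}, the first claim follows once we show that
$M(C\tau,T,\Delta)\leq2$. Except for actions on subsets, the second claim
follows from $|T|\leq n^c$.

Let $T$ be of Lie type and $1\neq g\in T$. There is an integer
$j\leq C\log|T|/\log|g^T|$ with $|\chi(g)/\chi(1)|^j\leq\chi(1)^{-4}$ for all
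irreducible $\chi$. Let $g_1,\ldots,g_j$ be independent random conjugates of
$g$. They all fix a given point with probability $\fpr(g)^j$. Let
$m_\chi\leq\chi(1)$ be the multiplicity of $\chi$ in the permutation character.
Then, for large $n$,
\[
\fpr(g)^j\leq E(\fpr(g_1\cdots g_j))
=\frac1n\sum_\chi m_\chi\chi(1)\Big(\frac{\chi(g)}{\chi(1)}\Big)^j
\leq\frac Cn\leq n^{-1/2}.
\]
So $\fpr(g)\leq|g^T|^{-\eps/\tau}$, and Corollary \ref{cor:zeta} applies.

Now let $T=A_m$ with $m$ large. Let $g\neq1$ move exactly $t$ of the $m$ points.
There are at most $m^t$ such elements. We can find $u=\lceil t/10\rceil\leq m/8$
disjoint pairs $\{x_j,x_j^g\}$ of moved points. There are three types of action.

\emph{Subsets.} If a random $k$-set contains exactly $Z$ of the points $x_j$,
then it contains all the corresponding $x_j^g$ with probability at most
$(k/(m-u))^Z\leq(2/3)^Z$. Comparing with sampling with replacement
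\cite[Theorem 4]{Hoeffding}, we get
\[
\fpr(g)\leq E\big((2/3)^Z\big)\leq\Big(1-\frac k{3m}\Big)^u\leq e^{-kt/(30m)}.
\]
Hence $M(C\tau,T,\Delta)\leq2$.

The number of points lying in none of $c$ random $k$-sets has mean
$\mu\geq m4^{-ck/m}$. By negative correlation its variance is at most $\mu$. If
$\mu\geq10$, then with probability greater than $1/2$ there are three such
points, and a $3$-cycle fixes all $c$ sets. So $Pb(c,T,\Delta)\geq1/2$ forces
$\mu<10$, whence $\tau\leq Cc$.

\emph{Partitions into $a$ parts of size $k$.} Since $n\leq a^m$, we have
$\tau\geq\eps\log m/\log a$. So it is enough to show that
$\fpr(g)\leq a^{-\eps t}$. We obtain a random partition from a random colouring
with $a$ colours, each used $k$ times. A prescribed colouring of the $t$ moved
points has probability at most $k^t/(m(m-1)\cdots(m-t+1))\leq(e/a)^t$.

Suppose that $g$ preserves the partition. The parts cut the moved points into
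$p$ non-empty pieces, each of size at least $2$. Let $g$ have $o\leq a$ orbits
on the pieces and $\gamma$ non-trivial cycles on the points. Consider an orbit of
$l$ pieces of size $s$, covering $\gamma'$ cycles. Then $\gamma'\leq s$, and
$\gamma'\leq s/2$ if $l=1$. In both cases $\gamma'-1+l\leq3ls/4$. Summing over
the orbits gives $\gamma-o+p\leq3t/4$.

To specify the colouring of the moved points, choose a leading cycle and the
number $l$ for each orbit. For every other cycle, choose its leading cycle and
the piece containing its first point. Finally, colour the pieces. The number $l$
is at most the length of each cycle in its orbit, and the product of all cycle
lengths is at most $2^t$. So there are at most $C^ta^{3t/4}$ colourings, and
$\fpr(g)\leq C^ta^{-t/4}$. This suffices if $a$ exceeds an absolute constant
$a_0$.

Let $a\leq a_0$, and fix the permutation which $g$ induces on the colours.
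Reveal the colours of $x_1,x_1^g,x_2,x_2^g,\ldots$ in turn. Each $x_j^g$ has the
required colour with probability at most $k/(m-2u)\leq2/3$. Hence
$\fpr(g)\leq a!\,(2/3)^{t/10}$. If $t<k$, no part can be moved, and the factor
$a!$ may be dropped. Since $k\geq m/a_0$ is large, $\fpr(g)\leq a^{-\eps t}$ in
both cases.

\emph{Primitive stabilizers.} Here a stabilizer in $H$ is primitive on the $m$
points and does not contain $A_m$. By Theorem \ref{thm:local}(2), it contains at
most $2^{Ct}$ conjugates of $g$. The centralizer of $g$ in the symmetric group on
its moved points has order at most $2^tt^{t/2}$. So $|g^T|\geq C^{-t}m^{t/2}$,
and $\fpr(g)\leq m^{-t/3}$ for large $m$. Hence $M(C,T,\Delta)\leq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perm}]
The upper bound is \eqref{eq:union}. For $g\neq1$ we have
$\fpr(g)^c\leq1-Pb(c)\leq1/2$. So it is enough to bound $M(Cc,G,\Omega)$ by an
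absolute constant. The lower bound then follows after increasing $C$.

Let $N$ be the socle of $G$, and let $\omega\in\Omega$. By the O'Nan--Scott
theorem \cite{LPS}, one of the following holds.
\begin{enumerate}
\item[(I)] $N$ is regular. Either $N$ is Abelian and $G_\omega$ is irreducible on
it, or $G$ is a twisted wreath product.
\item[(II)] $N=(T^j)^l$ and $\Omega=\Delta^l$, where $j\geq2$, $l\geq1$, and
$\Delta$ is the set of cosets of a full diagonal subgroup of $T^j$.
\item[(III)] $T^l\leq G\leq H\wr S_l$ in product action on $\Delta^l$, where
$l\geq1$ and $H\leq\sym(\Delta)$ is almost simple and primitive with socle $T$.
\end{enumerate}

In cases (I) and (II), let $G_\omega$ act on $V=N$ by conjugation. If $N$ is
non-Abelian, then the stabilizer in $G_\omega$ of a simple factor induces all its
inner automorphisms. So we are in the setting of Section 4. The map
$x\mapsto\omega^x$ from $V$ to $\Omega$ is $G_\omega$-equivariant and has fibres
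of equal size. Hence $Pb(c,G_\omega,V)\geq Pb(c,G,\Omega)\geq1/2$. We may take
$\beta=c$, and Corollary \ref{cor:converse} gives $M(Cc,G_\omega,V)\leq2$. By
transitivity, $M(s+1,G,\Omega)=M(s,G_\omega,\Omega)$ for $s>0$. So it remains to
check that
\begin{equation}\label{eq:compare}
\fpr_\Omega(g)\leq\fpr_V(g)^\eps\quad\text{for all }g\in G_\omega .
\end{equation}

In case (I) the two actions are equivalent. In case (II), both ratios are
products over the cycles of $g$ on the $l$ coordinates. A cycle of length
$u\geq2$ contributes at most $|\Delta|^{1-u}\leq|T|^{-ju/4}$ to $\fpr_\Omega(g)$
and at least $|T|^{-ju}$ to $\fpr_V(g)$. For a fixed coordinate, note that
\[
M(s+1,T^j,\Delta)=\sum_{x\in T}|x^T|^{-(j-1)s}\leq2
\]
for a suitable absolute constant $s$, by Corollary \ref{cor:zeta}. If $g$ does
not centralise this factor $T^j$, then $|T^j:C_{T^j}(g)|\geq4$, and Lemma
\ref{lem:comm} gives $\fpr_\Delta(g)\leq|T^j:C_{T^j}(g)|^{-\eps}$. This proves
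\eqref{eq:compare}.

In case (III), put $n=|\Delta|$. We have
$Pb(c,T,\Delta)^l\geq Pb(c,G,\Omega)\geq1/2$. Since $T$ is not regular on
$\Delta$, a constant tuple is not a base for it. Thus $(1-n^{-c})^l\geq1/2$, and
$l\leq n^c$. Also $|H|\leq|T|^2\leq n^{2c}$. By Theorem \ref{thm:almostsimple},
there is $t\leq Cc$ with $M(t,H,\Delta)\leq3/2$.

Let $B=G\cap H^l$. The first condition of Lemma \ref{lem:indep} holds for $B$,
because $\fpr_\Delta(x)^t\leq1/2$ for $1\neq x\in H$. The second holds because a
subgroup of $B$ which is faithful on $S$ embeds in $H^S$. Therefore
$M(s,B,\Omega)\leq2$ for all $s\geq c+2t$.

Let $s\geq c+2t$ be an integer. Sort the elements of $G$ by their permutation of
the coordinates and by their components at the moved coordinates. There are at
most $(l|H|)^u$ classes in which exactly $u$ coordinates are moved. A class with
set $U$ of moved coordinates is a coset of the subgroup $B_U$ of $B$ acting
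trivially on $U$. The coordinates in $U$ contribute at most $n^{-u/2}$ to each
fixed point ratio. Given an $s$-tuple on the other coordinates, the coset has no
more elements fixing it than $B_U$ has. So the class contributes at most
$n^{-us/2}M(s,B,\Omega)$ to $M(s,G,\Omega)$. If also $s\geq8c$, then
\[
M(s,G,\Omega)\leq2\sum_{u\geq0}\big(l\,|H|\,n^{-s/2}\big)^u\leq4 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:basic}]
Put $\sigma=\log|G|/\log n\geq1$. Since $M(js)-1\leq(M(s)-1)^j$, it is enough by
\eqref{eq:union} to show that $M(C\sigma,G,\Omega)\leq3/2$. For almost simple
groups this is Theorem \ref{thm:almostsimple}. In the other cases let $V$ be the
socle. By \eqref{eq:compare}, it is enough to show that
$M(C\sigma,G_\omega,V)\leq3/2$.

In the affine case there is just one primitive block, so \eqref{eq:beta} holds
with $\beta=\sigma$. The claim is then \eqref{eq:explicit} with $j=k=1$.

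In the diagonal case, $V=T^k$ and $G_\omega\leq\Aut(T)\times P$. Here $P\leq S_k$
is the group induced on the factors, and it is primitive, or trivial with $k=2$.
The fixed point ratio of $(\alpha,\pi)$ on $V$ is at most $2^{-h(\alpha)}$ if
$\pi=1$, and at most $|T|^{-t/2}$ if $\pi$ moves $t\geq2$ factors. By Theorem
\ref{thm:local}(2), there are at most $\Lambda^t$ such $\pi$, where $\Lambda=k$ if
$P\geq A_k$ and $\Lambda=C$ otherwise. In both cases $\Lambda\leq|T|^{C\sigma}$.
Hence
\[
M(s,G_\omega,V)\leq1+\sum_{\alpha\neq1}2^{-sh(\alpha)}
+|T|^2\sum_{t\geq2}\big(\Lambda|T|^{-s/2}\big)^t .
\]
By Corollary \ref{cor:zeta}, this is at most $3/2$ when $s$ is a sufficiently
large absolute multiple of $\sigma$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BLS} T.~C.~Burness, M.~W.~Liebeck and A.~Shalev, Base sizes for simple
groups and a conjecture of Cameron, \emph{Proc. Lond. Math. Soc.} 98 (2009),
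116--162.
\bibitem{CK} P.~J.~Cameron and W.~M.~Kantor, Random permutations: some
group-theoretic aspects, \emph{Combin. Probab. Comput.} 2 (1993), 257--262.
\bibitem{DHM} H.~Duyan, Z.~Halasi and A.~Mar\'oti, A proof of Pyber's base size
conjecture, \emph{Adv. Math.} 331 (2018), 720--747.
\bibitem{DHP} H.~Duyan, Z.~Halasi and K.~Podoski, Random bases for coprime linear
groups, arXiv:1903.00692.
\bibitem{Fawcett} J.~B.~Fawcett, The base size of a primitive diagonal group,
\emph{J. Algebra} 375 (2013), 302--321.
\bibitem{GM} D.~Gluck and K.~Magaard, Base sizes and regular orbits for coprime
affine permutation groups, \emph{J. London Math. Soc.} 58 (1998), 603--618.
\bibitem{HLM} Z.~Halasi, M.~W.~Liebeck and A.~Mar\'oti, Base sizes of primitive
groups: bounds with explicit constants, \emph{J. Algebra} 521 (2019), 16--43.
\bibitem{HP} Z.~Halasi and K.~Podoski, Every coprime linear group admits a base
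of size two, \emph{Trans. Amer. Math. Soc.} 368 (2016), 5857--5887.
\bibitem{HSS} J.~H\k{a}z\l{}a, A.~Samorodnitsky and O.~Sberlo, On codes decoding
a constant fraction of errors on the BSC, \emph{Proc. 53rd ACM Symposium on
Theory of Computing} (2021), 1479--1488.
\bibitem{Hoeffding} W.~Hoeffding, Probability inequalities for sums of bounded
random variables, \emph{J. Amer. Statist. Assoc.} 58 (1963), 13--30.
\bibitem{LT} M.~Larsen and P.~H.~Tiep, Uniform character bounds for finite
classical groups, \emph{Ann. of Math.} 200 (2024), 1--70.
\bibitem{LPS} M.~W.~Liebeck, C.~E.~Praeger and J.~Saxl, On the O'Nan--Scott
theorem for finite primitive permutation groups, \emph{J. Austral. Math. Soc.
Ser. A} 44 (1988), 389--396.
\bibitem{LS99} M.~W.~Liebeck and A.~Shalev, Simple groups, permutation groups,
and probability, \emph{J. Amer. Math. Soc.} 12 (1999), 497--520.
\bibitem{LS01} M.~W.~Liebeck and A.~Shalev, Diameters of finite simple groups:
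sharp bounds and applications, \emph{Ann. of Math.} 154 (2001), 383--406.
\bibitem{LS05} M.~W.~Liebeck and A.~Shalev, Fuchsian groups, finite simple groups
and representation varieties, \emph{Invent. Math.} 159 (2005), 317--367.
\bibitem{Sam} A.~Samorodnitsky, An upper bound on $\ell_q$ norms of noisy
functions, \emph{IEEE Trans. Inform. Theory} 66 (2020), 742--748.
\bibitem{Seress} \'A.~Seress, \emph{Permutation Group Algorithms}, Cambridge
University Press, 2003.
\bibitem{Wielandt} H.~Wielandt, Eine Verallgemeinerung der invarianten
Untergruppen, \emph{Math. Z.} 45 (1939), 209--244.
\end{thebibliography}
\end{document}
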